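\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{fact}{Fact}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\poly}{poly}

\begin{document}
\title{Efficiently Learning Mixtures and Superpositions\\ of Fermionic Gaussian States}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Combinations of a few Gaussian states, such as sums of non-orthogonal Slater determinants, are a standard model for interacting fermions. We show that they can be learned from copies in polynomial time for any constant number of components. This holds both for mixtures of possibly mixed Gaussian states and for superpositions of pure ones, with no assumption on separation, weights or coefficients. To our knowledge, both problems were open even for two components.

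Our main tool is a fermionic version of the tensor product test functions that Liu and Moitra \cite{LM} used to isolate one component in a mixture of Mallows models. It recovers the covariance matrix of a component up to an error of constant rank. We also prove that the moments of degree at most $4k-2$ determine a mixture of $k$ Gaussian states, with an error in trace norm that is linear in the error in the moments, and that this degree is optimal.
\end{abstract}

\section{Introduction}

\subsection{Background}

A system of $n$ fermionic modes is described by Majorana operators $\gamma_1,\dots,\gamma_{2n}$ acting on a space of dimension $2^n$. A state $\sigma$ is \emph{Gaussian} if its moments obey Wick's theorem:
$$\tr(\sigma\gamma_{a_1}\cdots\gamma_{a_t})=\Pf(C_{\{a_1,\dots,a_t\}})\qquad\text{for all }a_1<\dots<a_t,$$
where $C$ is an antisymmetric matrix that we call the covariance matrix. Slater determinants, BCS states and thermal states of quadratic Hamiltonians are all Gaussian. One Gaussian state can be learned in polynomial time by estimating $C$ \cite{AG,BMEL}, and Chen et al.\ \cite{CFG} recently found the optimal number of copies.

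A single Gaussian state cannot describe strong interactions, and the usual remedy is to combine several. A pure state has \emph{Gaussian rank} at most $k$ if it is a linear combination of $k$ pure Gaussian states. Such states are the ansatz of non-orthogonal configuration interaction in chemistry. They approximate ground states of quantum impurity models \cite{BG}, and they underlie classical simulations of fermionic circuits \cite{DK}. Mixtures of Gaussian states play a similar role for noisy computation \cite{MCT}. They also include a well-studied classical model, since the diagonal Gaussian states are the product distributions on $\{0,1\}^n$. Feldman, O'Donnell and Servedio \cite{FOS} showed how to learn mixtures of any constant number of those.

Efficient algorithms are known for some non-Gaussian states. Mele and Herasymenko \cite{MH} learn states prepared with few non-Gaussian gates. Heo, Shin and Oh \cite{HSO} learn a family of products of non-Gaussian blocks that have been mixed by a Gaussian circuit. In both settings one Gaussian unitary makes the state simple, whereas each of our components has its own unitary. For example $|0^n\rangle+|1^n\rangle$ has Gaussian rank two, but for $n\ge 4$ its covariance matrix is zero, while the states in \cite{MH} have all but a few singular values equal to one. This leaves a basic question: can mixtures and superpositions of a constant number of Gaussian states be learned in polynomial time?

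\subsection{Our Results and Techniques}

We answer this question affirmatively. The components need not be identifiable, since on one mode every mixture of Gaussian states is itself Gaussian. So the goal is to approximate the state.

\begin{theorem}\label{thm:mix}
Fix $k$. Given copies of a mixture $\rho=w_1\sigma_1+\dots+w_k\sigma_k$ of arbitrary Gaussian states on $n$ modes, there is an algorithm with running time and copy complexity $\poly(n,\frac1\epsilon,\log\frac1\delta)$ that outputs a mixture $\hat\rho$ of at most $k$ Gaussian states such that $\|\rho-\hat\rho\|_1\le\epsilon$ with probability at least $1-\delta$. It only measures products of $O_k(1)$ Majorana operators on single copies.
\end{theorem}

\begin{theorem}\label{thm:sup}
Fix $k$. Suppose we are given copies of a unit vector $\psi=c_1g_1+\dots+c_kg_k$, where the $g_i$ are arbitrary pure Gaussian states on $n$ modes and the $c_i$ are arbitrary complex numbers.
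\begin{enumerate}
\item[(1)] There is an algorithm with running time and copy complexity $\poly(n,\frac1\epsilon,\log\frac1\delta)$ that outputs $\hat\psi=P_1g'_1+\dots+P_kg'_k$, where the $g'_j$ are Gaussian and the $P_j$ are polynomials of degree $O_k(1)$ in the Majorana operators.
\item[(2)] Given $R\ge\max(1,|c_1|,\dots,|c_k|)$, there is an algorithm with running time and copy complexity $\poly(n,R,\frac1\epsilon,\log\frac1\delta)$ that outputs a superposition $\hat\psi$ of at most $k$ Gaussian states.
\end{enumerate}
In both cases $\|\psi-\hat\psi\|\le\epsilon$ up to a global phase, with probability at least $1-\delta$.
\end{theorem}

The output in (1) is an explicit superposition of polynomially many Gaussian states. The point of (1) is that $R$ can be arbitrarily large, because nearly equal components can cancel. In both theorems the degree of the polynomial grows very quickly with $k$, and we do not try to optimize it.

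Our starting point is the method of Liu and Moitra \cite{LM} for mixtures of Mallows models. They choose a few pairs of elements on which every component becomes a rank one $2\times\dots\times2$ tensor. On each pair they take a vector orthogonal to one unwanted component, and the tensor product of these vectors isolates the component that remains. This test function is small enough to guess, and applying it together with two more elements reveals their relative order.

For Gaussian states, we replace pairs of elements by pairs of sparse vectors, chosen so that different pairs are uncorrelated in every component. Applying the test function together with $\gamma_a\gamma_b$ then gives the $(a,b)$ entry of one covariance matrix, up to a low rank error.

\begin{theorem}[Informal]
Consider a sum of a constant number of Gaussian operators, each multiplied by polynomials of constant degree. Suppose that the first is not negligible and that its covariance matrix differs from each of the others by a matrix of large constant rank. Then a test function on a constant number of modes recovers this covariance matrix up to an error of constant rank.
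\end{theorem}

The norm of the test function does not depend on the size of the terms it removes. This lets us remove the cross terms $|g_i\rangle\langle g_j|$ of a superposition, whose covariance matrices are unbounded. Components that differ by a low rank matrix cannot be isolated, so we learn them together as a cluster.

Our second ingredient is Newton interpolation in the exterior algebra, with the covariance matrices as nodes. It controls cancellation inside a cluster. It also gives the following bound, which lets us test candidate mixtures.

\begin{theorem}\label{thm:mom}
Let $X$ be a linear combination of $m$ Gaussian states on $n$ modes. If every moment of $X$ of degree at most $2m-2$ has absolute value at most $\mu$, then $\|X\|_1\le3(2n)^{2m-2}\mu$.
\end{theorem}

In Section~\ref{sec:lower} we show that the resulting degree $4k-2$ for mixtures is optimal, and that low degree moments do not suffice for superpositions.

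\subsection*{Further Related Work}

Arunachalam and Dutt \cite{AD} study the analogous problem for states with stabilizer decompositions. Chen and Moitra \cite{CM} prove an $n^{\Omega(\sqrt k)}$ statistical query lower bound for mixtures of product distributions, which suggests that the exponent in Theorem~\ref{thm:mix} must grow with $k$.

Several of our steps have precedents. Choosing an empty range of scales is a device of Moitra and Valiant \cite{MV}, and clustering with a gap in rank appears in the circuit reconstruction algorithm of Karnin and Shpilka \cite{KS}. Bakshi et al.\ \cite{BDJ} estimate the covariances of a classical Gaussian mixture up to low rank errors as an intermediate step. Compressing a state onto a few modes using its second moments is due to \cite{MH}.

\section{Preliminaries}

\subsection{Basic Notation}

Set $N=2n$. The $\gamma_a$ are Hermitian and satisfy $\gamma_a\gamma_b+\gamma_b\gamma_a=2\delta_{ab}$. We realize them as Pauli operators on $n$ qubits. For $I\subseteq[N]$, let $\gamma_I$ be the product in increasing order. For $v\in\mathbb C^N$, let $\gamma(v)=\sum_av_a\gamma_a$. We write $\|\cdot\|$ for the Euclidean or operator norm and $\|\cdot\|_1$ for the trace norm. The $j$th largest singular value is $s_j(\cdot)$, which is zero for $j>N$. Constants in $O(1)$ may depend on $k$ and on the integer parameters $m,d,r$ of a statement.

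Let $\Lambda$ be the exterior algebra over $\mathbb C$ with anticommuting generators $\theta_1,\dots,\theta_N$. Define $\theta_I$ and $\theta(v)$ as above, and let $\partial_a$ be the left derivative. For $f=\sum_If_I\theta_I$ we use
$$|f|=\sum_I|f_I|,\qquad\|f\|_2^2=\sum_I|f_I|^2,\qquad\|f\|_{(d)}=\max_{|I|\le d}|f_I|.$$
The first norm is submultiplicative. We identify an antisymmetric matrix $C$ with the two-form $\sum_{a<b}C_{ab}\theta_a\theta_b$. Two-forms commute, and $e^C=\sum_I\Pf(C_I)\theta_I$ has degree equal to the rank of $C$. If $\|C\|\le1$, then its coefficients have absolute value at most one.

\begin{definition}
The \emph{moment function} of an operator $X$ is $F_X=\sum_I\tr(X\gamma_I)\theta_I$.
\end{definition}

The map $X\mapsto F_X$ is a linear bijection.

\begin{definition}
Two matrices $C,C'$ are \emph{$(r,\tau)$-close} if $s_{r+1}(C-C')\le\tau$. They are \emph{$(r,\lambda)$-far} if $s_r(C-C')\ge\lambda$. We apply the same words to Gaussian states through their covariance matrices.
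\end{definition}

We often use Weyl's inequality $s_{i+j+1}(A+B)\le s_{i+1}(A)+s_{j+1}(B)$. It shows that the parameters of closeness add. It also shows that replacing one matrix of an $(r,\lambda)$-far pair by an $(r_0,\tau)$-close matrix leaves an $(r-r_0,\lambda-\tau)$-far pair.

\subsection{Gaussian States and Excitations}

The material in this subsection is standard \cite{Br,BG,RS}. An imaginary antisymmetric matrix is Hermitian. A real orthogonal change of basis brings it to a \emph{normal form} with $2\times2$ blocks $\nu_j\left(\begin{smallmatrix}0&i\\-i&0\end{smallmatrix}\right)$, where $\nu_j\ge0$. Call the matrix \emph{admissible} if every $\nu_j\le1$. \emph{Clipping} means replacing each $\nu_j$ by $\min(\nu_j,1)$. The Gaussian states are exactly the operators with moment function $e^C$ for an admissible $C$, and they are pure when every $\nu_j=1$.

Let $g$ be a pure Gaussian state with covariance matrix $C_g$. Then $\gamma(v)g=0$ exactly when $C_gv=-v$. These operators are spanned by annihilation operators $a_1,\dots,a_n$, which are unique up to a unitary change of basis. The vectors $\prod_{j\in J}a_j^\dagger\,g$ form an orthonormal basis of Gaussian states, and from $C_g$ we can compute polynomial size circuits that prepare them.

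A vector has \emph{at most $d$ excitations over $g$} if it only involves sets with $|J|\le d$. Given a subspace $W$ of the span of the $a_j^\dagger$, a vector \emph{lives on $W$} if it is a polynomial in the elements of $W$ applied to $g$. We write $\Pi_W$ for the projection onto these vectors.

\begin{fact}\label{fact:std}
Let $g$ and $h$ be pure Gaussian states, and let the $a_j$ be the annihilation operators of $g$.
\begin{enumerate}
\item[(1)] (Wick) If $\langle h|g\rangle\ne0$, then $F_{|g\rangle\langle h|}=\langle h|g\rangle e^C$ for a complex antisymmetric $C$.
\item[(2)] (Thouless) If $\langle g|h\rangle\ne0$, then $h=\langle g|h\rangle e^Ag$ for some $A=\sum_{j<l}A_{jl}a_j^\dagger a_l^\dagger$.
\item[(3)] (Bloch--Messiah) For a suitable choice of the $a_j$ and up to a phase,
$$h=\prod_{j\in J}a_j^\dagger\prod_l(\cos t_l+\sin t_l\,a_{2l-1}^\dagger a_{2l}^\dagger)\,g,$$
where the factors use disjoint modes and $0\le t_l\le\pi/2$. The nonzero singular values of $C_h-C_g$ are $2$, twice for each $j\in J$, and $2\sin t_l$, four times for each $l$ with $t_l>0$.
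\item[(4)] $\Pi_Wh$ is a scalar multiple of a pure Gaussian state.
\item[(5)] Pure Gaussian states have definite parity. Up to phases, those of one parity form an orbit of a connected Lie group. Hence, by analyticity, the ones not orthogonal to $g$ are open and dense among those with the parity of $g$.
\end{enumerate}
\end{fact}

Deleting the factors with $2\sin t_l\le\tau$ in (3) gives:

\begin{corollary}\label{cor:modes}
If $h$ is $(r,\tau)$-close to $g$ and $\tau<2$, then $h$ is within $n\tau$ of a Gaussian state of the same parity that lives on a space of at most $r$ modes over $g$.
\end{corollary}

\section{Basic Facts}

We first translate operations on moment functions into operations on operators. We then prove the interpolation formula and use it to control cancellation.

\subsection{Multiplying a Moment Function}

\begin{claim}\label{cl:mult}
Let $F_X=ze^C$ for a scalar $z$.
\begin{enumerate}
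\item[(1)] For every $\phi\in\Lambda$, the operator with moment function $\phi F_X$ has trace norm at most $|\phi|\,\|X\|_1$.
\item[(2)] If $P$ and $Q$ are polynomials in the Majorana operators, then $F_{PXQ}=e^C\phi$ with $\deg\phi\le\deg P+\deg Q$.
\end{enumerate}
\end{claim}
\begin{proof}
Suppose every monomial of $F_Y$ has degree congruent to $p$ modulo two. The anticommutation relations give
$$F_{Y\gamma_a}=(\theta_a+\partial_a)F_Y\qquad\text{and}\qquad F_{\gamma_aY}=(-1)^p(\theta_a-\partial_a)F_Y.$$
So $\theta_aF_Y$ is the moment function of $\frac12(Y\gamma_a+(-1)^p\gamma_aY)$, whose trace norm is at most $\|Y\|_1$. Iterating over each monomial of $\phi$ proves (1). For (2), note that $\partial_a(e^C\phi)=e^C((\partial_aC)\phi+\partial_a\phi)$. Thus each Majorana operator raises the degree of $\phi$ by at most one.
\end{proof}

\subsection{Interpolating the Exponential}

\begin{lemma}\label{lem:newton}
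Let $A_1,\dots,A_m$ be two-forms with $|A_i|\le L$, where $L\ge N^2/2$, and let $f=\sum_iz_ie^{A_i}$. Then
$$f=\sum_{j=0}^{m-1}\frac{q_j}{j!}\,\mathbb E\big[e^{t_1A_1+\dots+t_{j+1}A_{j+1}}\big],$$
where $t$ is uniform on the probability simplex, $q_j$ is homogeneous of degree $2j$, and $|q_j|\le(2L)^j\|f\|_{(2m-2)}$.
\end{lemma}
\begin{proof}
For scalars $x_1,\dots,x_m$, Newton's interpolation formula and the Hermite--Genocchi formula for divided differences \cite{dB} give
$$e^{x_i}=\sum_{j=0}^{m-1}\frac{1}{j!}\prod_{l\le j}(x_i-x_l)\;\mathbb E\big[e^{t_1x_1+\dots+t_{j+1}x_{j+1}}\big].$$
This is an identity of power series, so it holds for the commuting nilpotent elements $A_i$. Summing over $i$ gives the formula, with
$$q_j=\sum_iz_i\prod_{l\le j}(A_i-A_l)=\sum_{S\subseteq[j]}p_{j-|S|}\prod_{l\in S}(-A_l),\qquad p_s=\sum_iz_iA_i^s.$$
Now $p_s/s!$ is the part of $f$ of degree $2s$. Hence $|p_s|\le s!\binom N{2s}\|f\|_{(2m-2)}\le L^s\|f\|_{(2m-2)}$ for $s<m$, and the bound on $q_j$ follows.
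\end{proof}

The coefficients $z_i$ do not appear in this bound. As a result, cancellation between close Gaussian states cannot amplify their highly excited parts.

\begin{lemma}\label{lem:tail}
Let $r\ge1$ and let $g,g_1,\dots,g_k$ be pure Gaussian states, with each $g_i$ being $(r,\tau)$-close to $g$. Let $\Pi$ project onto the vectors with at most $3kr$ excitations over $g$. Then every $v$ in the span of the $g_i$ satisfies $\|v-\Pi v\|\le N^{O(1)}\tau\|v\|$.
\end{lemma}
\begin{proof}
We may assume that $\tau\le N^{-b}$ for a large constant $b$. The two parity sectors are orthogonal and are preserved by $\Pi$, so we may also assume that all the $g_i$ have the same parity. By Corollary~\ref{cor:modes}, there are Gaussian states $h_i$ with $\|g_i-h_i\|\le n\tau$ that live on a common space $W$ of at most $kr$ modes.

Applying Fact~\ref{fact:std}(5) inside $W$, we find a Gaussian state $g'$ that lives on $W$ and is orthogonal to none of the $h_i$. The quantity $\max_{g'}\min_i|\langle g'|h_i\rangle|$ is therefore a positive continuous function of $(h_1,\dots,h_k)$. Its domain is a compact set that depends only on $k$, $\dim W$ and the parity. So we can choose $g'$ with all overlaps at least a constant, and the same then holds for its overlaps with the $g_i$.

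Write $g_i\propto e^{A_i}g'$ and $h_i\propto e^{A'_i}g'$ as in Fact~\ref{fact:std}(2). The coefficients of these two-forms are ratios of amplitudes. Hence $A'_i$ only involves the modes in $W$, $|A'_i|=O(1)$, and $|A_i-A'_i|\le N^{O(1)}\tau$.

The creation operators of $g'$ generate an exterior algebra, in which $|\cdot|$ bounds the operator norm. We have $v=fg'$ with $f=\sum_iz_ie^{A_i}$. The coefficients of $f$ are amplitudes of $v$, so they are at most $\|v\|$ in absolute value. Lemma~\ref{lem:newton} thus applies with $|q_j|\le N^{O(1)}\|v\|$. Replace each $A_i$ by $A_i'$ inside the expectations, leaving the $q_j$ as they are. This changes $v$ by at most $N^{O(1)}\tau\|v\|$. The new vector has at most $2k-2$ excitations outside $W$, and so at most $kr+2k\le3kr$ excitations over $g$.
\end{proof}

\section{Identifiability}

We now show that low degree moments determine a mixture, and construct the test functions that separate one term from the others.

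\subsection{Moments Control the Trace Norm}

\begin{proof}[Proof of Theorem~\ref{thm:mom}]
Apply Lemma~\ref{lem:newton} to $F_X$ with $L=N^2/2$. A convex combination of admissible matrices is admissible, so each exponential inside an expectation is the moment function of a state. By Claim~\ref{cl:mult}(1),
$$\|X\|_1\le\sum_{j<m}\frac{|q_j|}{j!}\le\mu\sum_{j<m}\frac{N^{2j}}{j!}\le3N^{2m-2}\mu.$$
\end{proof}

\subsection{Isolating a Single Term}

A \emph{test function} is an element $T\in\Lambda$. For $f\in\Lambda$, set $\langle T,f\rangle=\sum_JT_Jf_J$, and let $\Gamma_T(f)$ be the antisymmetric matrix with entries $\langle T\theta_a\theta_b,f\rangle$. Expanding a determinant shows that
\begin{equation}\label{eq:sub}
\langle\theta(x_1)\cdots\theta(x_t),f\rangle\ \text{ is the coefficient of }\xi_1\cdots\xi_t\text{ in }f(\xi_1x_1+\dots+\xi_tx_t).
\end{equation}
Here the $\xi_j$ are new anticommuting variables and the $x_j\in\mathbb C^N$ are arbitrary.

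We need sparse test functions, for which the following claim suffices.

\begin{claim}\label{cl:sparse}
If an $N\times N$ matrix $A$ has $s_r(A)\ge\lambda>0$, then some $r\times r$ submatrix has smallest singular value at least $\lambda N^{-r}$.
\end{claim}
\begin{proof}
We have $A^\dagger A\succeq\lambda^2V^\dagger V$ for an $r\times N$ matrix $V$ with orthonormal rows. By Cauchy--Binet, some $r$ columns of $V$ have determinant at least $N^{-r/2}$ in absolute value. Their singular values are at most one, so the smallest is at least $N^{-r/2}$. The same columns of $A$ then have $s_r\ge\lambda N^{-r/2}$. Now repeat the argument for the rows.
\end{proof}

\begin{lemma}\label{lem:iso}
Let $\ell=4m(d+3)$ and $\lambda\le1$. Let $C_1,\dots,C_m$ be complex antisymmetric matrices, where $\|C_1\|\le1$ and $C_1$ is $(m\ell,\lambda)$-far from each of the others. For every $I\subseteq[N]$ with $|I|\le d$, there is a test function $T$ in $O(1)$ variables, of degree at most $\ell-2$ and with $|T|\le(N/\lambda)^{O(1)}$, such that:
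\begin{enumerate}
\item[(1)] If $j\ne1$ and $\deg\phi\le d$, then $\langle T,e^{C_j}\phi\rangle=0$ and $\Gamma_T(e^{C_j}\phi)=0$.
\item[(2)] If $\deg\phi\le|I|$, then $\langle T,e^{C_1}\phi\rangle=\phi_I$, and $\Gamma_T(e^{C_1}\phi)-\phi_IC_1$ has rank at most $\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
Set $\lambda'=\lambda N^{-m\ell}$. By Claim~\ref{cl:sparse}, there is a set $S\supseteq I$ of size $O(1)$ such that the $S\times S$ submatrix of each $C_j-C_1$, $j\neq1$, has $s_{m\ell}\ge\lambda'$.

We build a list of vectors supported on $S$, beginning with the basis vectors $e_i$ for $i\in I$. We then append $(m-1)(d+3)$ \emph{blocks} $(u_t,v_t)$ of unit vectors, with $d+3$ blocks assigned to each $j\ne1$. If block $t$ is assigned to $j$, write $x_t=u_t^\top C_jv_t$ and $y_t=u_t^\top C_1v_t$. We require that $|x_t-y_t|\ge\lambda'$ and that
\begin{equation}\label{eq:orth}
z^\top C_lu_t=z^\top C_lv_t=0\quad\text{for all $l\in[m]$ and all vectors $z$ listed before block $t$.}
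\end{equation}
The full list has fewer than $\ell/2$ vectors, so \eqref{eq:orth} confines $u_t$ and $v_t$ to a subspace of $\mathbb C^S$ of codimension $c<m\ell/2$. When a bilinear form is restricted to such a subspace in both arguments, its norm is at least its original $(2c+1)$st singular value. So the required block exists.

Let $T_0$ be the test function in the variables of $I$ for which $\langle T_0,f\rangle=(e^{-C_1}f)_I$, and set
$$T=T_0\prod_t\frac{\theta(u_t)\theta(v_t)-x_t}{y_t-x_t}.$$
We have $|T_0|\le2^d$ and $|\theta(u_t)\theta(v_t)|\le N$. Since $|y_t|\le1$, we also have $|x_t|/|y_t-x_t|\le1+1/\lambda'$. This bounds $|T|$, however large the other $C_j$ are.

To compute $\Gamma_T(e^{C_j}\phi)_{ab}$, substitute
$$\theta=\sum_{i\in I}\zeta_ie_i+\sum_t(\alpha_tu_t+\beta_tv_t)+\xi e_a+\xi'e_b.$$
Write $C_j(\zeta)$ for the restriction of $C_j$ to $I$, in the variables $\zeta$. By \eqref{eq:orth}, $e^{C_j}\phi$ becomes
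$$e^{C_j(\zeta)}\prod_t\big(1+(u_t^\top C_jv_t)\alpha_t\beta_t\big)\cdot Q,\qquad Q=\big(1+(C_j)_{ab}\xi\xi'\big)(1+\xi L_a)(1+\xi'L_b)\,\tilde\phi.$$
Here $\tilde\phi$ is the image of $\phi$, and $L_a$ is the linear form in $\zeta,\alpha,\beta$ whose coefficients are the numbers $(C_jz)_a$ for $z$ in our list. By \eqref{eq:sub}, the entry we want is obtained as follows. In each block, apply the functional
$$1\mapsto\frac{-x_t}{y_t-x_t},\qquad\alpha_t\beta_t\mapsto\frac1{y_t-x_t},\qquad\alpha_t,\beta_t\mapsto0.$$
Then multiply by $e^{-C_1(\zeta)}$ and take the coefficient of $\zeta_I\xi\xi'$.

Suppose $j\ne1$. Each monomial of $Q$ contains at most $d+2$ block variables, so it misses some block $t$ assigned to $j$. The factor in that block is $1+x_t\alpha_t\beta_t$, which is sent to zero.

Suppose $j=1$. The two exponentials in $\zeta$ cancel. In a term that uses $\xi L_a$, no other factor can use $\xi$, so no other factor depends on $a$. These terms add up to $\sum_z(C_1z)_a\,\kappa_{z,b}$ for some numbers $\kappa_{z,b}$, which is a matrix of rank less than $\ell/2$. The same holds for the terms that use $\xi'L_b$ but not $\xi L_a$. In every other term, $\zeta_I$ must come from $\tilde\phi$. Because $\deg\phi\le|I|$, only the monomial $\phi_I\zeta_I$ contributes. Then $\xi\xi'$ comes with the coefficient $(C_1)_{ab}$, and each block factor $1+y_t\alpha_t\beta_t$ is sent to one. These terms give $\phi_I(C_1)_{ab}$.

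The claims about $\langle T,\cdot\rangle$ follow from the same computation without $\xi$ and $\xi'$.
\end{proof}

\subsection{Robust Linear Independence}

\begin{corollary}\label{cor:ind}
Under the conditions of Lemma~\ref{lem:iso}, if $f=\sum_je^{C_j}\phi_j$ and every $\phi_j$ has degree at most $d$, then $|\phi_1|\le(N/\lambda)^{O(1)}\|f\|_{(\ell)}$.
\end{corollary}
\begin{proof}
Let $T$ be the test function for $I$, and let $\phi^>$ be the part of $\phi_1$ of degree greater than $|I|$. Then $(\phi_1)_I=\langle T,f\rangle-\langle T,e^{C_1}\phi^>\rangle$, which is at most $|T|(\|f\|_{(\ell)}+|\phi^>|)$ in absolute value. Now induct downwards on $|I|$, starting from $d$.
\end{proof}

Next we check that these results apply to the cross terms of a superposition.

\begin{lemma}\label{lem:cross}
Let $g_1,\dots,g_m$, with $m\le k$, be pure Gaussian states that are pairwise $(2j+1,\lambda)$-far, where $\lambda\le1$. Let $v=\sum_iv_i$, where $v_i$ has at most $d\ge1$ excitations over $g_i$.
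\begin{enumerate}
\item[(1)] Up to an arbitrarily small error, $F_{|v\rangle\langle v|}$ is a sum of $m^2$ terms $e^C\phi$ with $\deg\phi\le2d+1$. For each $i$, one of them is $F_{|v_i\rangle\langle v_i|}$, with $C=C_{g_i}$, and this matrix is $(j,\lambda/3)$-far from the matrix of every other term.
\item[(2)] If $j\ge24k^4d$, then $\|v_i\|\le(N/\lambda)^{O(1)}\|v\|$ for every $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $v_i=P_ig_i$ with $\deg P_i\le d$, and consider the term $|v_p\rangle\langle v_q|$. Put $g=g_p$. If $g_q$ has the same parity as $g$, put $h=g_q$. Otherwise put $h=\gamma_1g_q$ and absorb a factor $\gamma_1$ into $P_q$. This changes the covariance matrix of $g_q$ by a matrix of rank at most two. If $\langle h|g\rangle=0$, which requires $p\neq q$, perturb $h$ by an arbitrarily small amount using Fact~\ref{fact:std}(5). By Fact~\ref{fact:std}(1) and Claim~\ref{cl:mult}(2), the term now has moment function $e^C\phi$ with $\deg\phi\le2d+1$, where
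$$\delta_{ab}+C_{ab}=\langle h|\gamma_a\gamma_b|g\rangle/\langle h|g\rangle.$$

Let $Q=(\mathrm{Id}-C_g)/2$. This is an orthogonal projection, and $\bar Q=\mathrm{Id}-Q$. A vector $x$ in its range has $\gamma(x)g=0$, so $Cx=-x=C_gx$. Thus $D=C_g-C_{g_i}$ satisfies $DQ=(C-C_{g_i})Q$. Since $D$ is imaginary, $D=DQ-\overline{DQ}$, and Weyl's inequality gives
$$s_{2j-1}(C_g-C_{g_i})\le2s_j(C-C_{g_i}).$$
Similarly, if $C_hx=x$ then $\langle h|\gamma(x)=0$, so $Cx=x$. Hence the same inequality holds with $h$ in place of $g$. Unless $p=q=i$, one of the two left hand sides is at least $2\lambda/3$. This proves (1).

For (2), note that $4k^4(2d+4)\le24k^4d$, so Corollary~\ref{cor:ind} applies to the term $F_{|v_i\rangle\langle v_i|}=e^{C_{g_i}}\phi$. The constant coefficient of $\phi$ is $\|v_i\|^2$, and every moment of $|v\rangle\langle v|$ is at most $\|v\|^2$ in absolute value.
\end{proof}

\section{The General Algorithm}

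Our two algorithms begin in the same way. In the analysis we group the components into clusters that are far from each other. By guessing a test function, we find a \emph{reference} Gaussian state that is close to a given cluster. Once the references are known, the contribution of each cluster can be found by linear algebra. Each guess has polynomially many possible values and we try all of them. This produces a list of hypotheses, which we test at the end.

\subsection{Choosing the Clusters}\label{sec:clusters}

Let $C_1,\dots,C_k$ be the covariance matrices of the components. For a nonempty $A\subseteq[k]$, write $C_A=C_{\min A}$. Let $r_t=2(10^5k^8)^t$ and $r^*=r_{k^2}$. For each $A$ and each $r\in\{r_0,\dots,r_{k^2-1}\}$ we define a polynomial $\phi_{A,r}$ of degree at most $7kr$.
\begin{itemize}
\item For a mixture, $\phi_{A,r}=\sum_{i\in A}w_ie^{\Delta_i}$, where $\Delta_i$ keeps the $r/2$ largest blocks in the normal form of $C_i-C_A$.
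\item For a superposition, let $\psi_A=\sum_{i\in A}c_ig_i$. Let $\tilde\psi_A$ be its projection onto at most $3kr$ excitations over $g_{\min A}$. Define $\phi_{A,r}$ by $F_{|\tilde\psi_A\rangle\langle\tilde\psi_A|}=e^{C_A}\phi_{A,r}$.
\end{itemize}

Consider the first $r^*$ singular values of every $C_i-C_j$, together with the largest absolute value of a coefficient in each homogeneous part of each $\phi_{A,r}$. The number $K$ of these quantities is bounded in terms of $k$. Let $\eta=\epsilon/(10NR)$, where $\epsilon\le1$ and we take $R=1$ except in Theorem~\ref{thm:sup}(2). Let $M$ be a large constant. By the pigeonhole principle, there is a scale $\lambda=\eta^{M^t}$ with $0\le t\le K$ such that none of these quantities lies in $[\lambda^M,\lambda)$.

\begin{definition}
A quantity is \emph{bounded} if it is at most $\lambda^{-b}$, and \emph{negligible} if it is at most $\lambda^{aM-b}$, for constants $a,b>0$ that depend on $k$ but not on $M$. We write $\approx$ for equality up to a negligible error. For elements of $\Lambda$ this refers to $\|\cdot\|_{(r^*)}$. We say \emph{$r$-close} to mean $(r,\tau)$-close for a negligible $\tau$.
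\end{definition}

Both $N$ and $R$ are bounded. A negligible quantity stays negligible when we multiply it by a bounded one or take its square root. We make only a constant number of such estimates, so we can fix $M=M(k)$ last, large enough that each negligible quantity below is at most $\lambda^3$. Every fixed power of $1/\lambda$ is then polynomial in $n$, $R$ and $1/\epsilon$.

For each pair $i,j$, count how many of the first $r^*$ singular values of $C_i-C_j$ are at least $\lambda$. There are fewer than $k^2$ pairs, so for some $t<k^2$ no count lies strictly between $r=r_t$ and $r'=r_{t+1}$. Thus every pair is either $(r,\lambda^M)$-close or $(r',\lambda)$-far. The first relation is transitive, because $2r<r'$ and $2\lambda^M<\lambda$. Its classes are the \emph{clusters}.

From now on we write $\phi_A=\phi_{A,r}$. A cluster is \emph{heavy} if $\phi_A$ has a coefficient of absolute value at least $\lambda$. For any other cluster, the constant coefficient of $\phi_A$ is negligible. This coefficient is $\sum_{i\in A}w_i$ for a mixture and $\|\tilde\psi_A\|^2$ for a superposition. We also set
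$$\ell=40k^3r\qquad\text{and}\qquad\hat r=r+6\ell\le241k^3r.$$

The algorithm guesses $\lambda$, $r$, and the number and sizes of the heavy clusters. It estimates all moments of degree at most $r^*$ to within $\eta^{M^{K+1}}\le\lambda^M$. Each $\gamma_I$ is a Pauli operator up to a phase, so by Hoeffding's inequality this takes polynomially many copies and fails with probability at most $\delta/2$. We assume it succeeds and call the estimate $\hat F$.

\subsection{Finding the References}

\begin{lemma}\label{lem:ref}
From $\hat F$ we can compute, in polynomial time, a list that contains for every heavy cluster $A$ an admissible matrix $C'_A$ that is $6\ell$-close to $C_A$. For a superposition, $C'_A$ is the covariance matrix of a pure state $g'_A$.
\end{lemma}
\begin{proof}
We first claim that $\hat F\approx f$, where $f$ is a sum of at most $k^2$ terms $e^C\phi$ with $\deg\phi\le7kr$. Moreover each cluster contributes a term $e^{C_A}\phi_A$, whose matrix is $(k^2\ell,\lambda/3)$-far from the matrices of all other terms.

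For a mixture, take $f=\sum_Ae^{C_A}\phi_A$ and use $C_i\approx C_A+\Delta_i$. For a superposition, let $\mu=\max_A\|\psi_A\|$, where $A$ ranges over the clusters. By Lemma~\ref{lem:tail}, $\|\psi_A-\tilde\psi_A\|\le\tau\mu$ for a negligible $\tau$. By Lemma~\ref{lem:cross}(2) applied to $\sum_A\tilde\psi_A$,
$$(1-\tau)\mu\le\max_A\|\tilde\psi_A\|\le\lambda^{-O(1)}(1+k\tau\mu).$$
It follows that
\begin{equation}\label{eq:bdd}
\text{every }\|\psi_A\|\text{ is bounded, and }\psi_A\approx\tilde\psi_A.
\end{equation}
So $\psi\approx\sum_A\tilde\psi_A$, and Lemma~\ref{lem:cross}(1) gives the claim.

Now let $A$ be heavy. Choose $I$ of largest size with $|(\phi_A)_I|\ge\lambda$. By the choice of $\lambda$, the part of $\phi_A$ of degree greater than $|I|$ is negligible. Take the test function from Lemma~\ref{lem:iso}, which applies since $4k^2(7kr+3)\le\ell$, and divide it by $(\phi_A)_I$. The result $T$ has $|T|$ bounded and satisfies
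$$\Gamma_T(\hat F)\approx C_A+E,\qquad\operatorname{rank}E\le\ell.$$
This remains true if we round the coefficients of $T$ to a grid of width $\lambda^M$. Since $T$ involves $O(1)$ variables, we can guess it.

Let $H=i\operatorname{Im}\Gamma_T(\hat F)$, taken entrywise. It is imaginary, antisymmetric and $2\ell$-close to $C_A$. By Weyl's inequality, at most $2\ell$ of its singular values exceed one by more than a negligible amount. For a mixture, we clip $H$. For a superposition, all singular values of $C_A$ equal one, so also at most $2\ell$ singular values of $H$ fall short of one by more than a negligible amount. In this case we set every $\nu_j$ in the normal form of $H$ to one. Either way the result is $4\ell$-close to $H$.
\end{proof}

From now on we assume that we have guessed the references correctly. Two consequences will be used:
\begin{equation}\label{eq:refs}
C_i\text{ is $\hat r$-close to }C'_A\text{ for }i\in A,\qquad\text{the }C'_A\text{ are pairwise }(r'/2,\lambda/2)\text{-far}.
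\end{equation}

\subsection{Finding the Components of a Mixture}

By \eqref{eq:refs}, for $i$ in a heavy cluster $A$ we can write $C_i\approx C'_A+\Delta'_i$. Here $\Delta_i'$ is imaginary and antisymmetric, with rank at most $\hat r$ and norm at most two. Let $\phi'_A=\sum_{i\in A}w_ie^{\Delta'_i}$. Then $\hat F\approx\sum_Ae^{C'_A}\phi'_A$, where the sum is over the heavy clusters.

Use least squares to find polynomials $\hat\phi_A$ of degree at most $\hat r$ such that $\sum_Ae^{C'_A}\hat\phi_A$ best matches $\hat F$ in degrees up to $r^*$. The residual is negligible, because the $\phi'_A$ are a feasible solution. Since $r'/2\ge4k^2(\hat r+3)$, Corollary~\ref{cor:ind} applied to the differences shows that $\hat\phi_A\approx\phi'_A$ for each $A$.

It remains to split each cluster into Gaussian states. The decomposition need not be unique, and we have to find one whose matrices are admissible.

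\begin{lemma}\label{lem:split}
Given $C'_A$ and $\hat\phi_A$, we can compute in polynomial time a list that contains weights $\tilde w_i\ge0$ and admissible matrices $\tilde C_i$, for $i\in A$, with $\sum_{i\in A}\tilde w_ie^{\tilde C_i}\approx e^{C'_A}\phi'_A$.
\end{lemma}
\begin{proof}
Abbreviate $C=C'_A$, $\phi=\phi'_A$ and $\hat\phi=\hat\phi_A$. Write $\Delta'_i=Y^\top K_iY$, where $Y$ is a real matrix with $m\le k\hat r$ orthonormal rows and the $K_i$ are imaginary and antisymmetric with $\|K_i\|\le2$. We guess $m$. Then $\phi=\chi(Y\theta)$ for $\chi=\sum_iw_ie^{K_i}$. We will show that only a constant number of statistics of $Y$ matter, and then match them by dynamic programming.

The derivative $\partial_v\phi$ vanishes for $v\in\ker Y$. So the quadratic form $v\mapsto\|\partial_v\hat\phi\|_2^2$ on $\mathbb R^N$ has at most $m$ eigenvalues that are not negligible. Let the rows of $Z$ be its top $m$ orthonormal eigenvectors. Summing over an orthonormal basis of $\ker Z$ gives
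$$\|\phi-\phi(Z^\top Z\theta)\|_2^2\le\sum_v\|\partial_v\phi\|_2^2\approx0.$$
Thus $\phi\approx\omega(Z\theta)$ for a polynomial $\omega$ in $m$ variables with $\|\omega\|_2=O(1)$.

Fix a negligible $\tau=\lambda^{aM-b}$ such that $\|C+\Delta'_i\|\le1+\tau$ for all $i$. Let $H=(1+2\tau)\mathrm{Id}+C$, whose eigenvalues lie in $[2\tau,3]$. The statistics we need are
$$\Sigma(Y)=(YY^\top,\ YZ^\top,\ YH^{-1}Y^\top).$$
In the basis that puts $C$ in normal form, $H^{-1}$ is block diagonal. So $\Sigma(Y)$ is a sum of $n$ contributions, each depending on two columns of $Y$. Restrict the entries of $Y$ to a grid of width $\tau^6$ in $[-1,1]$, and round each contribution to the same width. The partial sums then take polynomially many values, since they have constant dimension. Scanning the pairs of columns in order, we compute all attainable sums and store one matrix for each. The total rounding error is $O(N\tau^5)$. Hence some stored matrix $\tilde Y$ matches each part of $\Sigma(Y)$ to within $\tau^4$ in operator norm, and we guess it.

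We check the moments first. By Cauchy--Binet, $\|\chi(Y\theta)-\omega(Z\theta)\|_2^2$ is a polynomial in the entries of $YY^\top$ and $YZ^\top$, with $O(1)$ degree and coefficients. It is negligible at $Y$, and therefore at $\tilde Y$. So $\chi(\tilde Y\theta)\approx\phi$, which gives
$$\sum_iw_ie^{C+\tilde Y^\top K_i\tilde Y}\approx e^C\phi.$$

Next we check admissibility. Let $G=YH^{-1}Y^\top$ and $\tilde G=\tilde YH^{-1}\tilde Y^\top$. The matrices $H^{-1/2}Y^\top K_iYH^{-1/2}$ and $G^{1/2}K_iG^{1/2}$ have the same nonzero eigenvalues. These are at least $-1$ because $H+\Delta'_i\succeq0$. We have $\|G^{1/2}-\tilde G^{1/2}\|\le\|G-\tilde G\|^{1/2}\le\tau^2$, and both square roots have norm at most $\tau^{-1/2}$. So the eigenvalues of $\tilde G^{1/2}K_i\tilde G^{1/2}$ are at least $-1-\tau$. This means that $H+\tilde Y^\top K_i\tilde Y\succeq-\tau H$, and so
$$C+\tilde Y^\top K_i\tilde Y\succeq-(1+5\tau)\mathrm{Id}.$$
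The spectrum of this matrix is symmetric about zero, so its norm is at most $1+5\tau$.

Finally, we guess the $w_i$ and $K_i$ to within $\tau$ and clip the resulting matrices. These last changes are negligible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
For each sequence of guesses, collect the components from Lemma~\ref{lem:split} and rescale the weights to sum to one. This gives polynomially many mixtures of at most $k$ Gaussian states. For the correct guesses, the moment function is $\approx F_\rho$. Output the candidate $\hat\rho$ that minimizes $\|F_{\hat\rho}-\hat F\|_{(4k-2)}$. Then $\|F_{\hat\rho}-F_\rho\|_{(4k-2)}$ is negligible. By Theorem~\ref{thm:mom} with $m=2k$, so is $\|\hat\rho-\rho\|_1$, and in particular it is at most $\epsilon$.
\end{proof}

\subsection{Finding the Amplitudes of a Superposition}

For superpositions we need one more kind of measurement. Let $b=U|0^n\rangle$ and $b'=U'|0^n\rangle$ for known circuits $U$ and $U'$. Then
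$$|b'\rangle\langle b|=\tfrac12U'U^\dagger-\tfrac12U'(\mathrm{Id}-2|0^n\rangle\langle0^n|)U^\dagger.$$
So Hadamard tests on single copies estimate $\langle b|\psi\rangle\langle\psi|b'\rangle$ to any inverse polynomial accuracy in polynomial time. They also estimate $\langle b|b'\rangle$. We use polynomially many such estimates, with total failure probability at most $\delta/2$.

\begin{proof}[Proof of Theorem~\ref{thm:sup}(1)]
Let $d=3k\hat r$. List as $b_1,b_2,\dots$ the basis vectors with at most $d$ excitations over $g'_A$, for all heavy clusters $A$. By \eqref{eq:bdd}, \eqref{eq:refs} and Lemma~\ref{lem:tail}, each heavy $\psi_A$ is within a negligible distance of the span of its own basis vectors. The other $\psi_A$ are negligible. Hence $\psi\approx\sum_jx_jb_j$ for a bounded vector $x$, in which the terms belonging to $A$ approximate $\psi_A$.

We have $r'/2\ge48k^4d+1$. So Lemma~\ref{lem:cross}(2) shows that the Gram matrix $G_{jl}=\langle b_j|b_l\rangle$ has a bounded inverse. The matrix $B_{jl}=\langle b_j|\psi\rangle\langle\psi|b_l\rangle$ satisfies $B\approx Gxx^\dagger G$. We estimate the entries of $G$ and $B$ to within $\lambda^M$ and compute $G^{-1}BG^{-1}\approx xx^\dagger$. Its top eigenvalue and eigenvector give $x$, up to a global phase and a negligible error. After absorbing the phase into $\psi$, we have an explicit vector $\hat\psi_A\approx\psi_A$ with at most $d$ excitations over $g'_A$, for each heavy $A$. The candidate $\hat\psi=\sum_A\hat\psi_A$ has the required form.

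It remains to choose among the guesses. Discard a guess if the estimate of $G$ has an eigenvalue below $\lambda^M$, or if a coefficient exceeds $\lambda^{-M}$. For every other candidate, use Hadamard tests to estimate $\|\hat\psi\|^2$ and $|\langle\psi|\hat\psi\rangle|^2$ to within $\epsilon^4/100$. This determines
$$\min_t\|\hat\psi-e^{it}\psi\|^2=1+\|\hat\psi\|^2-2|\langle\psi|\hat\psi\rangle|$$
to within $\epsilon^2/4$. The candidate with the smallest estimate is within $\epsilon$ of $\psi$ up to a phase.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sup}(2)]
We continue from the vectors $\hat\psi_A$. The $c_i$ are now bounded. So by \eqref{eq:refs} and Corollary~\ref{cor:modes}, $\psi_A$ is within a negligible distance of a vector that lives on $m=\min(k\hat r,n)$ modes over $g'_A$. Let the $a_j$ be the annihilation operators of $g'_A$. The positive semidefinite matrix with entries $\langle\hat\psi_A|a_j^\dagger a_l|\hat\psi_A\rangle$ can be computed from the coefficients of $\hat\psi_A$, and it has at most $m$ eigenvalues that are not negligible.

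Change the basis of modes to diagonalize this matrix, and let $W$ be spanned by the $m$ most occupied modes. The projection $\mathrm{Id}-\Pi_W$ is dominated by the number operator of the remaining modes. Therefore
$$\psi_A\approx\Pi_W\psi_A=\sum_{i\in A}c_i\Pi_Wg_i.$$
By Fact~\ref{fact:std}(4), each term is a Gaussian state on the $O(1)$ known modes of $W$, times a scalar of absolute value at most $R$. We guess these states and scalars to within $\lambda^M$ from a net of polynomial size. One guess gives a superposition of at most $k$ Gaussian states that is $\approx\psi$. We select a candidate as in part (1).
\end{proof}

\section{Lower Bounds}\label{sec:lower}

We end with two limits on what low degree moments can reveal. The first uses the finite difference construction from \cite{LM}, and shows that the degree in Theorem~\ref{thm:mom} cannot be lowered for differences of mixtures.

\begin{claim}
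For $n\ge16k^2$, there are two mixtures $\rho,\rho'$ of $k$ Gaussian states that agree on all moments of degree less than $4k-2$ and satisfy $\|\rho-\rho'\|_1\ge1$.
\end{claim}
\begin{proof}
For $0\le i\le2k-1$, let $\sigma_i$ be the diagonal state in which each mode is occupied independently with probability $p_i=i/(2k-1)$. Give it weight $\binom{2k-1}{i}2^{2-2k}$. Let $\rho$ consist of the even $i$ and $\rho'$ of the odd $i$. A moment of $\sigma_i$ of degree less than $4k-2$ is a polynomial in $i$ of degree at most $2k-2$, so its alternating binomial sum vanishes. By Chebyshev's inequality, the fraction of occupied modes in $\sigma_i$ is within $1/(4k)$ of $p_i$ with probability at least $3/4$. Measuring it reveals the parity of $i$ with at least that probability, which gives the bound on the trace norm.
\end{proof}

The second shows why Theorem~\ref{thm:sup} needs measurements beyond those of Theorem~\ref{thm:mix}.

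\begin{claim}
There are two orthogonal states of Gaussian rank at most two that agree on all moments of degree less than $n$.
\end{claim}
\begin{proof}
Take $(|0^n\rangle\pm|1^n\rangle)/\sqrt2$. Each Majorana operator changes the occupation of one mode, so $\langle1^n|\gamma_I|0^n\rangle=0$ whenever $|I|<n$.
\end{proof}

\end{document}
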